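\documentclass[10pt,oneside]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Sph}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\hook}{\mathbin{\lrcorner}}
\newcommand{\Lie}{\mathcal L}
\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\im}{Im}

\title{\textbf{Nearly K\"ahler six-manifolds without circle actions}}
\author{Claude}
\date{Autonomous unpublished manuscript}

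\begin{document}
\maketitle

\begin{abstract}
We construct infinitely many compact, simply connected nearly K\"ahler six-manifolds that admit no non-trivial smooth circle action. We also obtain nearly K\"ahler rational homology spheres whose second homology is any cyclic group of order prime to six. Both families come from a general theorem for gluing Taub--NUT and Atiyah--Hitchin spaces along surfaces in a circle quotient of $\Sph^3\times\Sph^3$.
\end{abstract}

\tableofcontents

\section{Introduction}

Among almost Hermitian manifolds, Gray \cite{Gray} singled out those on which $\nabla J$ is skew-symmetric. In dimension six, once the K\"ahler case is discarded and the scale is fixed, his condition reads as follows.

\begin{definition}
A \emph{nearly K\"ahler structure} on a six-manifold is an $\mathrm{SU}(3)$-structure $(\sigma,\psi_\pm)$ such that
\[
d\sigma=3\psi_+,\qquad d\psi_-=-2\sigma\wedge\sigma.
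\]
\end{definition}

The metric then satisfies $\mathrm{Ric}=5g$. Nearly K\"ahler six-manifolds are exactly the links of Riemannian cones with holonomy in $\mathrm G_2$ \cite{Bar}.

Compact examples have been found by means of symmetry. The homogeneous ones live on $\Sph^6$, $\mathbb{CP}^3$, $F_{1,2}(\C^3)$ and $\Sph^3\times\Sph^3$ \cite{Butruille}, and Foscolo and Haskins \cite{FH} found two structures of cohomogeneity one. All six have a two-torus symmetry. This led Russo and Swann \cite{RS,Russo} to study torus actions through multi-moment maps, and Moroianu and Nagy \cite{MN} treated three-torus actions. Very recently Zhou \cite{Zhou} constructed infinitely many structures of cohomogeneity two on $\Sph^2\times\Sph^4$, by gluing Taub--NUT spaces along two spheres in a collapsing quotient of $\Sph^3\times\Sph^3$. He announces five further families, with the analytic details omitted. All five have $b_2>0$, and in one of them the metrics have finite isometry group.

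One may then ask whether a manifold carrying a nearly K\"ahler structure must at least have some continuous symmetry as a smooth manifold. Our aim is to show that it need not.

\begin{theorem}\label{thm:A}
Let $m\ge0$, and let $n\ge1$ be prime to $6$. There is a compact, simply connected nearly K\"ahler six-manifold $M_{m,n}$ with
\[
H_2(M_{m,n};\Z)\cong\Z^m\oplus\Z_n,\qquad b_3(M_{m,n})=2m.
\]
\end{theorem}

\begin{theorem}\label{thm:B}
The manifolds $M_{1,n}$ admit no non-trivial smooth circle action.
\end{theorem}

Thus there are nearly K\"ahler manifolds of infinitely many homotopy types on which \emph{every} Riemannian metric has finite isometry group. No reduction by a continuous group, in particular no multi-moment map, can reach them. In Wall's classification \cite{Wall}, $M_{1,1}$ is the spin manifold with $H^2=\Z u$, $u^3=6$, $p_1=0$ and $b_3=2$.

The manifolds $M_{0,n}$ are rational homology spheres. This class is of interest because it contains every linearly stable, simply connected nearly K\"ahler six-manifold \cite{SWW}. To our knowledge its only member known before was $\Sph^6$, and no simply connected example was known to have torsion in its homology. We do not decide whether $M_{0,n}$ is stable.

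We start from a circle bundle with short fibres over $B=(\Sph^3\times\Sph^3)/\Sph^1$, singular along a surface. We divide by a finite group, some elements of which reverse the fibres, and fill in bundles of Taub--NUT and Atiyah--Hitchin spaces. The background and the Taub--NUT surgery along spheres are those of Zhou. Our gluing theorem allows surfaces with no continuous symmetry, and the examples depend on immersed Delaunay-type tori whose lifts to $B$ are embedded.

The joint use of the two fibres goes back to Sen \cite{Sen} and was made rigorous in dimension four by Foscolo \cite{Foscolo}. Bundles of gravitational instantons were used in $\mathrm G_2$ geometry by Joyce and Karigiannis \cite{JK}, and our gauge fixing is that of Joyce \cite{Joyce}. The obstruction to circle actions is a variant, allowing torsion, of a theorem of Dessai and Wiemeler \cite{DW}.

The general results come first: the gluing theorem is stated in Section~\ref{sec:general} and proved in Section~\ref{sec:proof}. Section~\ref{sec:surfaces} describes the surfaces we use. Theorems \ref{thm:A} and \ref{thm:B} are proved in Sections \ref{sec:examples} and \ref{sec:circle}, which need nothing from Section~\ref{sec:proof}.

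\section{General results}\label{sec:general}

\subsection{Holomorphic surfaces}

Let $M_0=\Sph^3\times\Sph^3\subset\mathbb H^2$ carry its homogeneous nearly K\"ahler structure, with metric $g_0$. It is preserved by the action $(p,q)\mapsto(h_1p\bar h_3,h_2q\bar h_3)$ of $\mathrm{SU}(2)^3$. The circle $h_3=e^{it}$ acts freely, with orbits of constant length $2\pi\ell$. Let $U$ be its unit generator, and put $\theta_0=g_0(U,\cdot)$ and $F_0=d\theta_0$. The map $(p,q)\mapsto(p\bar q,pi\bar q)$ identifies the orbit space with
\[
B=\{(x,v)\in\Sph^3\times\Sph^3: x\perp v\}\cong\Sph^3\times\Sph^2,
\]
and $F_0/2\pi\ell$ generates $H^2(B;\Z)$.

The normaliser of the circle acts on $B$ through $\Gamma=\mathrm{SO}(4)\times\langle\kappa\rangle$, where $\kappa(x,v)=(x,-v)$. An element $g\in\Gamma$ multiplies $U$ by a sign $\chi(g)$, which is $1$ on $\mathrm{SO}(4)$ and $-1$ on $\kappa$. We call $g$ \emph{even} or \emph{odd} accordingly.

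A closed embedded surface $S\subset B$, possibly disconnected, is \emph{holomorphic} if the horizontal lifts of its tangent planes are complex lines. It is then oriented. On $\R\times M_0$, with coordinate $s$ on $\R$, consider the $\mathrm G_2$-structure
\[
\varphi_0=ds\wedge\sigma+\psi_+,\qquad \Psi_0=\tfrac12\sigma^2-ds\wedge\psi_-.
\]
Put $e^1=ds$ and let $e^2,e^3$ be an oriented orthonormal coframe of $S$. There are unique orthonormal coordinates $z=(z_1,z_2,z_3)$ on the normal space of $S$ in which $\varphi_0$ and $\Psi_0$ are
\begin{equation}\label{eq:model}
e^{123}-\sum e^i\wedge\omega_i,\qquad \tfrac12\omega_1^2-\sum e^{jl}\wedge\omega_i,
\end{equation}
with $\omega_i=\theta_0\wedge dz_i+dz_j\wedge dz_l$. Here and below $(ijl)$ runs over the cyclic permutations of $(123)$.

This identifies the normal bundle with $\R\oplus TS$, and we give it the Levi-Civita connection. An element $g\in\Gamma$ preserving $S$ acts on it by $\chi(g)(1\oplus g_*)$. Using the exponential map, we regard $z$ and $r=|z|$ as coordinates on a tubular neighbourhood of $S$, with projection $\pi$ to $S$. There $dz_i$ denotes the covariant differential.

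\subsection{The two fibres}

Let $\eps>0$ and $k\in\{1,-4\}$. Let $\Omega$ be the pullback of the area form of $\Sph^2$ to $\R^3\setminus\{0\}$. Take the circle bundle over $\R^3\setminus\{0\}$ with a connection $\theta$ of period $2\pi\eps$ and curvature $\frac12\eps k\Omega$. For $r>2\eps$ the forms
\begin{equation}\label{eq:GH}
\omega_i=\theta\wedge dz_i+V\,dz_j\wedge dz_l,\qquad V=1+\frac{\eps k}{2r},
\end{equation}
are a hyperk\"ahler triple. We need two complete hyperk\"ahler manifolds $X$; see \cite{AH} and \cite[Section 3]{Foscolo}.
\begin{enumerate}
\item For $k=1$, the triple extends to the \emph{Taub--NUT space} $X\cong\R^4$. Every bundle map covering $z\mapsto\pm Rz$, $R\in\mathrm{SO}(3)$, and sending $\theta$ to $\pm\theta$ extends to an isometry.
\item For $k=-4$, the bundle has an involution $\tau_X$ that covers $z\mapsto-z$, reverses $\theta$ and commutes with $\mathrm{SO}(3)$. The quotient is the end of the \emph{Atiyah--Hitchin space} $X$, whose $\mathrm{SO}(3)$-equivariant triple agrees with \eqref{eq:GH} up to terms exponentially small in $r/\eps$. This space is a plane bundle over $\mathbb{RP}^2$ with boundary $\Sph^3/Q_8$. A meridian of $\mathbb{RP}^2$ does not lift to a loop in the double cover of the end.
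\end{enumerate}
By \cite[Section 7]{HHM}, the Atiyah--Hitchin space has no $L^2$ harmonic forms, while those on the Taub--NUT space are the multiples of $d(V^{-1}\theta)$.

The forms \eqref{eq:GH} and $\frac12\omega_1^2$ have the primitives
\begin{equation}\label{eq:prim}
\begin{aligned}
\alpha_i&=-z_i\theta+\Bigl(\frac12+\frac{\eps k}{2r}\Bigr)(z_jdz_l-z_ldz_j),\\
\alpha_0&=-\Bigl(\frac13+\frac{\eps k}{4r}\Bigr)\theta\wedge\sum z_i\,dz_j\wedge dz_l.
\end{aligned}
\end{equation}
In both cases $X$ is rationally acyclic, and the reduced real cohomology of its end is spanned by $\theta\wedge\Omega$. Hence the triple and the volume form of $X$ have smooth equivariant primitives $\alpha_i^X,\alpha_0^X$ that differ from \eqref{eq:prim} by $O(\eps^3r^{-2})$, with the corresponding bounds on derivatives.

\subsection{The gluing theorem}

\begin{definition}
A \emph{configuration} consists of finite groups $G\lhd\hat G<\Gamma$ and a $\hat G$-invariant holomorphic surface $S_+$ with the following properties.
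\begin{enumerate}
\item[(C1)] The points of $B$ with non-trivial stabiliser in $G$ form a holomorphic surface $S_-$ disjoint from $S_+$. Each such stabiliser is generated by an odd involution, acting trivially on the tangent plane.
\item[(C2)] $[S_+]=4[S_-]$ in $H_2(B;\Z)$.
\item[(C3)] No non-zero function $f$ on $S_+$ satisfies $\Delta f=12f$ and $g^*f=\chi(g)f$ for all $g\in\hat G$.
\end{enumerate}
\end{definition}

Here $\Delta$ is the non-negative Laplacian. Put $S=S_+\cup S_-$, and let $k=1$ on $S_+$ and $k=-4$ on $S_-$. Extend $\Omega$ to a closed form on the punctured tubular neighbourhood, as the curvature of the vertical tangent bundle of the unit normal sphere bundle.

By (C2) there is a class in $H^2(B\setminus S;\Z)$ with value $k$ on the normal spheres. Represent it by a form $F_1/2\pi$ such that $F_1-\frac k2\Omega$ is smooth near $S$. After averaging, and adding a multiple of $F_0$ to restore the class, we have $g^*F_1=\chi(g)F_1$ for $g\in\hat G$.

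For a positive integer $N$ put $\eps=\ell/N$. Let $P_N\to B\setminus S$ be the circle bundle with a connection $\theta$ of period $2\pi\eps$ and curvature $F_0+\eps F_1$. Near $S$, the radial homotopy gives
\[
F_0+\eps F_1=\tfrac12\eps k\Omega+\pi^*F_S+d\gamma.
\]
The forms $F_S$ and $\gamma$ are smooth, uniformly in $N$, and $\gamma$ vanishes along $S$. On $S_-$ we have $F_S=0$ by symmetry.

Near $S_+$, the pair $(P_N,\theta-\gamma)$ is fibrewise isomorphic to the model with $k=1$. The isomorphisms covering oriented frames of $S_+$ form a principal $T^2$-bundle with connection. Let $X_+\to S_+$ be the associated bundle of Taub--NUT spaces.

Let $X_-\to S_-$ be the bundle of Atiyah--Hitchin spaces associated with the oriented frame bundle. The double cover of its end is a circle bundle with curvature $-2\eps\Omega$. The group $\hat G$ acts on this cover through its action on frames, composed with $\tau_X$ for odd elements.

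Call $N$ \emph{admissible} if the action of $\hat G$ lifts to $P_N$, with $g^*\theta=\chi(g)\theta$, in such a way that near $S_-$ the pair $(P_N,\theta-\gamma)$ is equivariantly isomorphic to this double cover. For admissible $N$, fill the ends of $P_N/G$ with $X_+/G$ and $X_-/G$. The result is a closed six-manifold $M_N$ with an action of $\hat G/G$.

\begin{theorem}\label{thm:glue}
For every configuration and every sufficiently large admissible $N$, the manifold $M_N$ carries a nearly K\"ahler structure.
\end{theorem}

\section{Proof of the gluing theorem}\label{sec:proof}

In this section all forms on a cylinder $\R\times M$ are independent of $s$. The forms we construct are invariant under $\hat G$, and constants implied by $\lesssim$ are independent of $N$.

\subsection{Cones}

Put $d_c=d+c\,ds\wedge{}=e^{-cs}\circ d\circ e^{cs}$. For $c\neq0$, a $d_c$-closed form $u$ has the primitive $c^{-1}\partial_s\hook u$. Consequently a primitive given near a closed subset of $M$ extends to a global one.

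Write $\Theta(\varphi)=\star_\varphi\varphi$ for a positive three-form $\varphi$. Its derivative is \cite[Section 10.3]{Joyce}
\begin{equation}\label{eq:DTheta}
D\Theta(\delta)=\star_\varphi\bigl(-\delta+\tfrac73\pi_1\delta+2\pi_7\delta\bigr).
\end{equation}

\begin{lemma}\label{lem:cone}
Let $M$ be closed and connected. If a positive three-form on $\R\times M$ satisfies $d_3\varphi=0$ and $d_4\Theta(\varphi)=0$, then $M$ has a nearly K\"ahler structure.
\end{lemma}

\begin{proof}
The form $e^{3s}\varphi$ is torsion-free, so its metric $g$ is Ricci-flat. By \cite{Bar} it suffices to show that $g$ is a cone over $M$. This is a case of a theorem of Gauduchon \cite{Gauduchon}, and we include a short argument.

On functions on $M$, the operator $e^{2s}\Delta_g$ is elliptic and has no term of order zero. The kernel of its adjoint is therefore spanned by a positive function. In other words, the harmonic functions in $e^{-5s}C^\infty(M)$ are the multiples of a positive one, say $b^{-5}$.

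By \cite{Colding}, $\Delta_g(|\nabla b|^2b^{-5})$ is a non-zero constant times $b^{-7}|\mathrm{Hess}_0\,b^2|^2$, where $\mathrm{Hess}_0$ is the trace-free Hessian. Its integral over $0\le s\le1$ vanishes by homogeneity. Thus $\mathrm{Hess}_0\,b^2=0$ and $|\nabla b|$ is constant. So $g$ is a cone over a level set of $b$, and such a level set is a graph over $M$.
\end{proof}

Given a metric on $M$, let $\star$ be the Hodge star of the product metric on $\R\times M$. Every $d_3$-closed three-form is $\delta=d_3a=3ds\wedge a+da$ for a two-form $a$ on $M$. For a four-form $e={*e'}-ds\wedge{*e''}$ one computes
\begin{equation}\label{eq:lin}
d_4(e-\star d_3a)=0\iff(d^*d-12)a=d^*e''-4e'.
\end{equation}

We use two facts from \cite{MS}. The eigenvalues of $\Delta$ on functions on $M_0$ lie in $\frac32\Z$, and $M_0$ has no co-closed primitive $(1,1)$-eigenform with eigenvalue $12$.

\begin{lemma}\label{lem:kernel}
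The kernel of $d^*d-12$ on two-forms on $M_0$ is $\R\sigma$.
\end{lemma}

\begin{proof}
If $a$ is in the kernel, then $\delta=e^{3s}d_3a$ is closed and co-closed on the cone, and $|\delta|$ is independent of $s$. The components $\pi_1\delta$ and $\pi_7\delta$ correspond to a harmonic function and a harmonic one-form. Both are parallel, by Bochner's formula and the maximum principle. The holonomy is $\mathrm G_2$, so after subtracting a multiple of $\sigma$ from $a$ we have $\delta\in\Lambda^3_{27}$.

Then $\delta$ corresponds to a trace-free, divergence-free symmetric tensor $h$ in the kernel of the Lichnerowicz Laplacian. Since $\nabla\partial_s=\mathrm{Id}$, both $h(\partial_s,\cdot)$ and $h(\partial_s,\partial_s)$ are harmonic. The latter is homogeneous of degree two, and it vanishes because $14$ is not an eigenvalue on $M_0$.

So $h(\partial_s,\cdot)=e^{2s}\lambda$, where $\lambda$ is a co-closed one-form on $M_0$ with $\Delta\lambda=10\lambda$. Such a form is Killing. The vector field $h(\lambda^\sharp)$ is then divergence-free, and its flux through the level $s$ is $e^{7s}\int|\lambda|^2$. Hence $\lambda=0$. This means that $a$ is primitive of type $(1,1)$. It is also co-closed, so $a=0$.
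\end{proof}

\subsection{The approximate solution}

Let $u$ be a $U$-invariant tensor on $M_0$, defined over $B\setminus S$. Replacing $\theta_0$ by $\theta$ gives a tensor $u^N$ on $P_N$. This operation commutes with $\Theta$, and for forms
\begin{equation}\label{eq:transplant}
d(u^N)=(du)^N+\eps F_1\wedge(U\hook u).
\end{equation}
We write $u=O(r^c)$ if this bound holds for $u$ and for all its iterated Lie derivatives along horizontal lifts of vector fields on $B$ tangent to $S$.

Fix a small $r_0>0$. Let $\bar g_N$ be a metric on $M_N$ that equals the submersion metric of $X_\pm$ for $r\le r_0$, equals $g_0^N$ for $r\ge2r_0$, and interpolates in between. The rescaled metrics $\eps^{-2}\bar g_N$ have uniformly bounded geometry. Let $\rho$ be a weight comparable to $\eps$ on the cores of the fibres, to $r$ on their ends, and to $1$ away from $S$.

Choose finitely many vector fields $W$ on $M_N$, of two kinds. Those of the first kind are horizontal lifts to $X_\pm/G$ of fixed fields spanning $T(S/G)$, cut off beyond $r=r_0$. Those of the second kind are $\theta$-horizontal lifts of fixed compactly supported fields on $(B\setminus S)/G$, which span the tangent bundle where $r\ge r_0/2$. The curvature of $X_\pm$ acts on the fibres by Killing fields of bounded length, so $W$ and $\Lie_W\bar g_N$ are bounded.

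On $M_N$ we write $u=O(f)$ if $|u|+\rho|\nabla u|+\sum|\Lie_Wu|\lesssim f$. The operation $u\mapsto u^N$ respects the two notations. Let $\|\cdot\|_0$ be the $L^2$ norm for the measure $\eps^{-1}\mathrm{vol}$, and put
\[
\|u\|_1=\|u\|_0+\sum\|\Lie_Wu\|_0.
\]

\begin{prop}\label{prop:approx}
There are a $d_3$-closed positive three-form $\varphi_N=O(1)$, a $d_4$-closed four-form $\Psi_N=O(1)$ and a constant $c_1$ independent of $N$ such that
\[
\Psi_N+\eps c_1\Xi=f_N\Theta(\varphi_N)+\xi_N\wedge\varphi_N-e_N .
\]
Here $\Xi$ is the restriction of $\Psi_N$ to $M_N$, the terms $f_N-1$, $\xi_N$, $e_N$ are $O(\eps^{3/4})$, and $\|e_N\|_1\lesssim\eps^{15/8}$.

The metric of $\varphi_N$ is $ds^2+g_N+O(\eps^{3/4})$, where $g_N$ is a metric on $M_N$ with $|g_N-\bar g_N|\le Cr_0+o(1)$ and $C$ is independent of $r_0$.
\end{prop}

\begin{proof}
Let $u=O(r^{-1/4})$ be a $d_c$-closed invariant form on $\R\times M_0$. The radial homotopy integral converges together with all derivatives tangent to $S$. Near $S$ it gives
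\begin{equation}\label{eq:homotopy}
u=\pi^*u_S+d_cKu,\qquad Ku=O(r^{3/4}),
\end{equation}
where $u_S$ is a smooth $d_c$-closed form on $\R\times M_0|_S$. If $u$ is smooth, $u_S$ is its restriction.

\emph{Step 1: the singular term.} Write \eqref{eq:prim}, with $\theta_0$ in place of $\theta$, as $\alpha^{(0)}+\eps\alpha^{(1)}$. By \eqref{eq:model} and \eqref{eq:homotopy}, $\varphi_0$ and $\Psi_0$ have global primitives that near $S$ are
\[
A_0=\tfrac13e^{23}+\sum e^i\wedge\alpha_i^{(0)}+O(r^2),\qquad
A_0'=\alpha_0^{(0)}-\sum e^{jl}\wedge\alpha_i^{(0)}+O(r^2).
\]
Let $A_1=\sum e^i\wedge\alpha_i^{(1)}$ and $A_1'=\alpha_0^{(1)}-\sum e^{jl}\wedge\alpha_i^{(1)}$, cut off at a fixed distance from $S$. Put
\[
\varphi_1=d_3A_1+F_1\wedge(U\hook A_0),\qquad \Psi_1=d_4A_1'+F_1\wedge(U\hook A_0').
\]
Insert \eqref{eq:GH} in \eqref{eq:model}. The two resulting forms are affine in $V$; call their $V$-derivatives $\dot\varphi$ and $\dot\Psi$. Then
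\[
(\varphi_1,\Psi_1)=\frac k{2r}(\dot\varphi,\dot\Psi)+O(1),
\]
and along $S$ we have, for all $t>-1$,
\begin{equation}\label{eq:affine}
\Theta(\varphi_0+t\dot\varphi)=\Psi_0+t\dot\Psi.
\end{equation}
Hence $e_1=D\Theta(\varphi_1)-\Psi_1$ is $O(1)$.

\emph{Step 2: the first-order correction.} By \eqref{eq:lin} and Lemma \ref{lem:kernel}, there are a constant $c_1$ and a $d_3$-closed form $\delta_1$ such that
\[
\delta_1'=e_1-\star\delta_1-c_1{*\sigma}
\]
is $d_4$-closed. The map $e_1\mapsto\delta_1$ is pseudodifferential of order zero, and so are its iterated commutators with Lie derivatives. Thus all derivatives of $\delta_1$ along fields tangent to $S$ lie in $L^p$, for every finite $p$. The Sobolev inequality on dyadic annuli gives $\delta_1,\delta_1'=O(r^{-1/4})$.

In the notation of \eqref{eq:homotopy}, write $(\delta_1)_S=\delta_S+\theta_0\wedge b$ and $(\delta'_1)_S=\theta_0\wedge b'$. Here $\delta_S,b,b'$ are forms on $\R\times S$, and $d_3b=0$. We may add $(\Lie_Z\varphi_0,\Lie_Z\Psi_0)$ to $(\delta_1,\delta_1')$, where $Z$ is a smooth invariant vector field equal to $\sum Z_i\partial_{z_i}$ along $S$. This leaves $D\Theta(\delta_1)-\delta_1'$ unchanged. By \eqref{eq:model} it subtracts $(d_3\zeta,d_4{*\zeta})$ from $(b,b')$, where $\zeta=\sum Z_ie^i$ and $*$ is the Hodge star of $\R\times S$.

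Take $\zeta=\frac13\partial_s\hook b+d_3f$. Since
\[
d_4{*d_3f}=(12f-\Delta f)e^{123},
\]
condition (C3) lets us choose $f$ so that the new $b$ and $b'$ both vanish. Then $\delta_1$ and $\delta_1'$ have primitives
\[
A_2=\pi^*A_S+O(r^{3/4}),\qquad A_2'=O(r^{3/4}),
\]
where $A_S=\frac13\partial_s\hook\delta_S$ is a two-form on $S$. By \eqref{eq:DTheta},
\begin{equation}\label{eq:first}
D\Theta(\varphi_1+\delta_1)-(\Psi_1+\delta_1')=\eta+c_1{*\sigma},
\end{equation}
where $\eta=O(r^{-1/4})$ is a section of $\Lambda^4_1\oplus\Lambda^4_7$.

\emph{Step 3: patching.} On $r\ge\eps^{3/4}$ consider
\[
A=(A_0+\eps A_1+\eps A_2)^N,\qquad A'=(A_0'+\eps A_1'+\eps A_2')^N.
\]
We have $U\hook A_1=0$. Also $F_1\wedge(U\hook A_1')=O(r^{-1})$, since to leading order both factors are multiples of the area form of the normal spheres. So \eqref{eq:transplant} gives, up to $O(\eps^2r^{-5/4})$,
\[
d_3A=\bigl(\varphi_0+\eps(\varphi_1+\delta_1)\bigr)^N,\qquad
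d_4A'=\bigl(\Psi_0+\eps(\Psi_1+\delta_1')\bigr)^N.
\]
By \eqref{eq:affine}, the non-linear part of $\Theta(d_3A)$ is $O(\eps^2r^{-5/4})$ as well. Hence \eqref{eq:first} yields the required identity in this region, with $e_N=O(\eps^2r^{-5/4})$ and $f_N-1,\xi_N=O(\eps r^{-1/4})$. The contribution to $\|e_N\|_1$ is $O(\eps^2)$.

On $X_\pm$ use instead
\[
\tfrac13e^{23}+\sum e^i\wedge\alpha_i^X+\eps\pi^*A_S,\qquad \alpha_0^X-\sum e^{jl}\wedge\alpha_i^X.
\]
Their vertical derivatives, together with $e^{123}=d_3(\frac13e^{23})$, give the $\mathrm G_2$-structure \eqref{eq:model} built from the triple of $X$. The remaining terms of $d_3$ and $d_4$ are $O(\rho)$.

On $\eps^{3/4}\le r\le2\eps^{3/4}$ these primitives differ from $A$ and $A'$ by
\[
O(r^2+\eps r^{3/4}+\eps^3r^{-2})=O(\eps^{3/2}),
\]
with the corresponding bounds on higher derivatives. Interpolate there with a cut-off function, and apply $d_3$ and $d_4$ to define $\varphi_N$ and $\Psi_N$. Cut off $f_N-1$ and $\xi_N$ in the same annulus.

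In the region $r\le2\eps^{3/4}$ we get $e_N=O(\eps^{3/4})$. This region has measure $O(\eps^{9/4})$, so it contributes $O(\eps^{15/8})$ to $\|e_N\|_1$. Finally, $\varphi_N$ differs by $O(\eps^{3/4})$ from a structure of the form \eqref{eq:model} near $S$, and from $\varphi_0^N$ away from $S$. This gives the statement about the metric.
\end{proof}

\subsection{The spectral gap}

Write $\D=d+d^*$. On a Taub--NUT fibre let $\varpi$ be the multiple of $d(V^{-1}\theta)$ that has unit norm for the measure $\eps^{-1}\mathrm{vol}$. Then $|\varpi|\lesssim\eps^{1/2}\rho^{-2}$ and $g^*\varpi=\chi(g)\varpi$. On an Atiyah--Hitchin fibre put $\varpi=0$.

\begin{lemma}\label{lem:fibre}
For every compactly supported form $v$ on $X$ there is a constant $c$ with $\|\rho^{-1}(v-c\varpi)\|_0\lesssim\|\D v\|_0$.
\end{lemma}

\begin{proof}
By scaling, take $\eps=1$. The curvature is $O(\rho^{-3})$ and the volume growth is cubic. So the Weitzenb\"ock formula and Hardy's inequality bound $\|\nabla v\|_0+\|v/\rho\|_0$ by $\|\D v\|_0$ and the norm of $v$ on a compact set. Hence $\D$ has closed range on the corresponding completion, and it remains to find its kernel there.

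An element $v$ of the kernel is closed and co-closed. The Weitzenb\"ock term vanishes except on anti-self-dual two-forms, so the other components are parallel, hence zero. The refined Kato inequality $|\nabla v|^2\ge\frac32|\nabla|v||^2$ gives $\Delta|v|^{1/2}\lesssim\rho^{-3}|v|^{1/2}$.

By the mean value inequality, $v$ tends to zero at infinity. Compare $|v|^{1/2}$ with the supersolutions $Cr^{-9/10}+t(1+r^{-1/2})$ and let $t\to0$. We get $|v|\lesssim\rho^{-9/5}$. So $v$ is in $L^2$, and is a multiple of $\varpi$.
\end{proof}

\begin{prop}\label{prop:gap}
There is an open interval containing $12$ such that, for large $N$, the Laplacian on invariant forms on $(M_N,g_N)$ has the following properties.
\begin{enumerate}
\item On co-exact one-forms all eigenvalues exceed $9$.
\item On co-exact two-forms at most one eigenvalue, counted with multiplicity, lies in the interval.
\end{enumerate}
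\end{prop}

\begin{proof}
On $M_0$ the eigenvalues on co-closed one-forms are at least $10$, since $\mathrm{Ric}=5g_0$. On co-exact two-forms, $12$ is a simple eigenvalue by Lemma \ref{lem:kernel}.

Away from $S$, the metrics $\bar g_N$ correspond to invariant metrics on $M_0$. These converge to a metric $\bar g_0$ that is smooth on $M_0$ and satisfies $|\bar g_0-g_0|\le Cr_0$. By the min--max principle \cite{Dodziuk}, a $C^0$-small change of metric changes each eigenvalue on co-exact forms by a factor uniformly close to $1$. We may therefore fix $r_0$ small and work with $\bar g_N$ and $\bar g_0$. In view of (C3), it is enough to prove the following.

\emph{Claim.} Let $a$ be invariant co-exact eigenforms of degree one or two and of unit norm, with eigenvalues $\lambda\to\lambda_\infty$. Then a subsequence converges to a pair $(a_\infty,f)$, in a sense that preserves inner products. Here $a_\infty$ is a co-closed form on $(M_0,\bar g_0)$, and $f$ is a function on $S_+$ with $g^*f=\chi(g)f$ that is zero in degree one. Both satisfy the eigenvalue equation for $\lambda_\infty$.

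Put $u=a+\lambda^{-1/2}da$, so that $\D u=\lambda^{1/2}u$. Over a compact subset of $B\setminus S$ the curvature is bounded, so $\nabla u$ is bounded in $L^2$. The part of $u$ that is not circle invariant therefore has norm $O(\eps)$ there. The invariant part subconverges in $L^2_{\mathrm{loc}}$ to a solution $u_\infty$ of $\D u_\infty=\lambda_\infty^{1/2}u_\infty$.

Let $v$ be $u$ multiplied by a fixed cut-off function supported in $r\le r_0$ and equal to $1$ near $S$. On $X_\pm$ we have $\D=\D_V+\D_H+\mathcal C$. Here $\D_V$ and $\D_H$ are the vertical and horizontal parts, and $\mathcal C$ is contraction with the curvature of the bundle plus its adjoint. The operator $\mathcal C$ is uniformly bounded and changes the vertical degree by one. Parallel transport is isometric on the fibres, so $\D_V$ and $\D_H$ anticommute. It follows that $\|\D_Vv\|_0$ and $\|\D_Hv\|_0$ are bounded.

Let $b\wedge\varpi$ be the fibrewise orthogonal projection of $v$ onto $\varpi$, where $b$ is a form on $S_+$. This projection commutes with $\D_H$. So $b$ is bounded in the Sobolev space $W^{1,2}(S_+)$, and subconverges in $L^2$ to a form $b_\infty$.

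By Lemma \ref{lem:fibre}, $v=c\wedge\varpi+w$ with $\|w/\rho\|_0\lesssim1$. On each fibre, the norm of $\rho\varpi$ over $r\le r_0$ and the norm of $\varpi$ over $r\ge r_0$ are $O(\eps^{1/2})$. Hence $\|b-c\|_{L^2}\lesssim\eps^{1/2}$, and
\[
\|v-b\wedge\varpi\|_{L^2(\rho\le t)}\lesssim t+\eps^{1/2}.
\]
Thus $v-b\wedge\varpi$ does not concentrate at $S$, whereas $b\wedge\varpi$ concentrates there entirely. So inner products pass to the limit $(u_\infty,b_\infty)$, degree by degree.

Since $u_\infty/r\in L^2$, the equation for $u_\infty$ holds across $S$. Next, pair the equation for $u$ with $b'\wedge\varpi$, cut off as above, where $b'$ is a test form on $S_+$. The derivative of the cut-off contributes $O(\eps^{1/2})$. The term $\mathcal C(b'\wedge\varpi)$ concentrates at $S$ and is orthogonal to $b\wedge\varpi$, so it contributes $o(1)$. We conclude that $\D b_\infty=\lambda_\infty^{1/2}b_\infty$. The components of $(u_\infty,b_\infty)$ corresponding to the degree of $a$ form the required pair.
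\end{proof}

\subsection{The exact solution}

From now on $*$ and $\star$ refer to $g_N$. Let $[\cdot]_{1/2}$ be the H\"older seminorm on balls of radius comparable to $\eps$, and put
\[
\|u\|=\eps^{-7/4}\|u\|_1+\sup|u|+\eps^{1/2}[u]_{1/2}.
\]
Then $\|uu'\|\lesssim\|u\|\|u'\|$ for pointwise products, and $\|e_N\|\lesssim\eps^{1/8}$.

\begin{lemma}\label{lem:inverse}
For every invariant four-form $e$ there are $\delta=d_3a$ and $c\in\R$, depending linearly on $e$, such that
\[
d_4(e-\star\delta-c\,\Xi)=0,\qquad\|\delta\|+|c|\lesssim\|e\|.
\]
\end{lemma}

\begin{proof}
Put $\sigma_N=\partial_s\hook\varphi_N$. We have $d_3\sigma_N=3\varphi_N$ and $\star\varphi_N=\Psi_N+o(1)$. By \eqref{eq:lin},
\[
(d^*d-12)\sigma_N=d^*o(1)+o(1).
\]
So the exceptional eigenvalue of Proposition \ref{prop:gap} exists, and $\sigma_N$ is within $o(1)$ of its eigenspace in $L^2$. The same holds for ${*\Xi}=\sigma_N+o(1)$.

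Choose $c$ so that the right-hand side of \eqref{eq:lin}, for the form $e-c\,\Xi$, is orthogonal to this eigenspace. On the orthogonal complement, the spectrum of $d^*d$ stays away from $12$. Solving there gives $\|\delta\|_0+|c|\lesssim\|e\|_0$.

Lie derivatives commute with $d_3$ and $d_4$. Hence $\tilde a=\Lie_Wa$ solves \eqref{eq:lin} for
\[
\tilde e=\Lie_W(e-c\,\Xi)-(\Lie_W\star)\delta,\qquad\|\tilde e\|_0\lesssim\|e\|_1.
\]
The closed part of $\tilde a$ is that of $\tilde e'/3$, and its co-exact part is that of $W\hook da$. This bounds $\|\tilde a\|_0$. Pairing the equation with $\tilde a$ then bounds $\|d\tilde a\|_0$. Thus $\|\delta\|_1\lesssim\|e\|_1$.

Consider the $L^2$ norm of $\delta$ on the part $r\le r_0$ of a fibre of $X_\pm$. As a function on $S$, it is bounded by $\|\delta\|_1$ in $W^{1,2}(S)\subset L^8(S)$. By H\"older's inequality, the norm of $\delta$ on an $\eps$-ball near $S$ is therefore $\lesssim\eps^{3/4}\|\delta\|_1$. Away from $S$, the same argument with circle fibres and $W^{1,2}(B)\subset L^{10/3}(B)$ gives the better factor $\eps$.

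An $\eps$-ball has measure comparable to $\eps^5$. So the quadratic mean of $\delta$ on any such ball is $\lesssim\eps^{-7/4}\|\delta\|_1$. The Schauder estimate at scale $\eps$, for the elliptic system $d_3\delta=0$, $d_4{\star\delta}=d_4(e-c\,\Xi)$, now bounds $\|\delta\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:glue}]
For a three-form $\delta$, define $f_\delta$ and $\xi_\delta$ by $\pi_1\delta=f_\delta\varphi_N$ and $\star_{\varphi_N}\pi_7\delta=\xi_\delta\wedge\varphi_N$. Put
\[
\varphi=\varphi_N+\delta,\qquad f=f_N-\tfrac73f_\delta,\qquad\xi=\xi_N-2\xi_\delta.
\]
By \eqref{eq:DTheta} and Proposition \ref{prop:approx},
\[
f\Theta(\varphi)+\xi\wedge\varphi=\Psi_N+\eps c_1\Xi+e_N-\star\delta+Q(\delta).
\]
Here $Q(0)=0$, and $Q$ has Lipschitz constant $\lesssim\eps^{3/4}+t$ on the ball $\|\delta\|\le t$. Apply Lemma \ref{lem:inverse} to $e_N+Q(\delta)$. The contraction principle gives a $d_3$-closed form $\delta$ with $\|\delta\|\lesssim\eps^{1/8}$, and a constant $c=o(1)$, such that
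\begin{equation}\label{eq:final}
d_4\bigl(f\Theta(\varphi)+\xi\wedge\varphi\bigr)=c\,d_4\Xi=4c\,ds\wedge\Xi.
\end{equation}
The system is elliptic, so $\delta$ is smooth. It remains to show that $d_4\Theta=0$, where $\Theta=\Theta(\varphi)$.

In the rest of the proof we use the metric of $\varphi$, which is $ds^2+g_N+o(1)$. We recall the following identities from \cite{Bryant}, for a two-form $\beta$ and a vector $Y$:
\[
\beta\wedge\varphi=\star_\varphi(3\pi_7\beta-\beta),\quad
(Y\hook\varphi)\wedge\varphi=2Y^\flat\wedge\Theta,\quad
(Y\hook\varphi)\wedge\Theta=3\star_\varphi Y^\flat.
\]
Also $\Lambda^2_{14}\wedge\Theta=0$. Since $d_3\varphi=0$, we have $d_4\Theta=\tau_2\wedge\varphi$ for some $\tau_2\in\Lambda^2_{14}$.

Put $\beta=d_1\xi$. We first show that
\begin{equation}\label{eq:beta}
\|\beta\|_0\lesssim\|\pi_7\beta\|_0.
\end{equation}
Write $\beta=ds\wedge\lambda+d\lambda$, with $\lambda$ a one-form on $M_N$. Write also $\varphi=ds\wedge\sigma'+\psi$, so that $d\sigma'=3\psi$. Let $I=\eps^{-1}\int\lambda\wedge d\lambda\wedge\psi$. Integrating $\beta\wedge\beta\wedge\varphi$ and $ds\wedge\lambda\wedge\beta\wedge\varphi$ gives
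\[
5I=3\|\pi_7\beta\|_0^2-\|\beta\|_0^2,\qquad I=\langle ds\wedge\lambda,3\pi_7\beta-\beta\rangle .
\]
If $\lambda$ is replaced by its closed part in the last inner product, the result is zero by Stokes' theorem.

Suppose \eqref{eq:beta} fails, and normalise so that $\|\beta\|_0=1$ and $\|\pi_7\beta\|_0\to0$. Then the closed part of $\lambda$ tends to zero, $\|\lambda\|_0^2\to\frac15$ and $\|d\lambda\|_0^2\to\frac45$. This contradicts part 1 of Proposition \ref{prop:gap}, and proves \eqref{eq:beta}.

Now $ds\wedge\Xi=ds\wedge\Theta+o(1)$, so \eqref{eq:final} says that
\[
\beta=-f\tau_2-\tfrac12(df-4c\,ds)^\sharp\hook\varphi+o(1)c.
\]
Together with \eqref{eq:beta}, this gives
\begin{equation}\label{eq:tau}
\|\beta\|_0+\|\tau_2\|_0\lesssim\|df\|_0+|c|.
\end{equation}
Moreover $\beta\wedge\Theta=-\frac32\star_\varphi(df-4c\,ds+o(1)c)$ and $d_5(\beta\wedge\Theta)=-\langle\beta,\tau_2\rangle\mathrm{vol}$. For every function $w$ on $M_N$ we therefore have
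\[
\int\langle df-4c\,ds+o(1)c,\ dw-5w\,ds\rangle=-\frac23\int w\langle\beta,\tau_2\rangle .
\]
Note that $\langle df,ds\rangle=o(1)|df|$. Take $w=f-1$, which is uniformly $o(1)$. Using \eqref{eq:tau} we find $\|df\|_0\le o(1)|c|$. Then $w=1$ gives $|c|\lesssim c^2$.

Since $c=o(1)$, it follows that $c=0$ for large $N$. Hence $df=0$, and $\tau_2=0$ by \eqref{eq:tau}. Lemma \ref{lem:cone} completes the proof.
\end{proof}

\section{The product of three-spheres}\label{sec:surfaces}

Put $a_\pm=\bar p\,dp\pm\bar q\,dq$. The homogeneous structure on $M_0$ is given by (see \cite{BDDV} and \cite[Section 6]{Russo})
\[
g_0=\tfrac13|a_-|^2+\tfrac19|a_+|^2,\qquad J(a_-,a_+)=(-a_+/\sqrt3,\ \sqrt3\,a_-).
\]
The orthogonal complement of $U$ and $JU$ is defined by $a_\pm\perp i$. On it, $dx=pa_-\bar q$ and $dv=pa_+i\bar q$. It therefore projects onto the space of vectors $(\dot x,\dot v)$ with both entries in the plane $\langle x,v\rangle^\perp$. There
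\begin{equation}\label{eq:J}
g_0=\tfrac13|\dot x|^2+\tfrac19|\dot v|^2,\qquad J(\dot x,\dot v)=(I\dot v/\sqrt3,\ \sqrt3\,I\dot x),
\end{equation}
where $I$ is a quarter turn of that plane.

Identify $\R^4$ with $\C^2$, and write $x=(x_1,x_2)$, $v=(v_1,v_2)$ and $o=(1,0)$. Let $\iota_1\in\mathrm{SO}(4)$ be complex conjugation, and put $\iota_2=\diag(1,-1)$ and $\tau=\iota_1\kappa$.

\subsection*{Spheres and flat tori}

Put $y_\pm=(\sqrt3x\pm v)/2\in\Sph^3$, so that $\langle y_+,y_-\rangle=\frac12$. By \eqref{eq:J}, $J$ acts on $\dot y_\pm$ by $\pm I$, and $g_0=\frac29(|\dot y_+|^2+|\dot y_-|^2)$. Hence for $y\in\Sph^3$ the spheres
\[
\Sigma_y^\pm=\{y_\pm=y\}
\]
are holomorphic and have curvature $6$. They are exchanged by $\kappa$, and represent opposite generators of $H_2(B;\Z)$.

For $\alpha\in\R/\pi\Z$ let
\[
C_\alpha=\{x\in e^{i\alpha}\R^2,\ v\in ie^{i\alpha}\R^2\}.
\]
This is the fixed set of the involution $e^{2i\alpha}\tau$. By \eqref{eq:J} it is a flat holomorphic torus. The tori $C_\alpha$ are pairwise disjoint.

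\subsection*{Delaunay tori}

The function $\im(\bar x_2v_2)$ is, up to a factor, the multi-moment map of the two-torus generated by $U$ and the rotations of the second coordinate. For $0<\mu<1$ consider the following subset of its zero level:
\[
\mathcal T=\{\im(\bar x_2v_2)=0,\ |v_2|^2-3|x_2|^2=1-\mu^2\}.
\]
On $\mathcal T$ write $(x_2,v_2)=(a,b)e^{i\vartheta_2}$, with $a$ real and $b>0$. Then $\mathbf x=(x_1,a)$ and $\mathbf v=(v_1,b)$ are orthonormal in $\C\times\R$. Let $c$ be the last component of $\mathbf n=\mathbf v\times\mathbf x$. We have $a^2+b^2+c^2=1$, and so $4a^2+c^2=\mu^2$. Put
\[
2a=\mu\cos\vartheta_0,\qquad c=-\mu\sin\vartheta_0,\qquad\vartheta_1=\arg x_1.
\]
Then $\mathcal T$ is a three-torus with coordinates $(\vartheta_0,\vartheta_1,\vartheta_2)$.

By \eqref{eq:J}, the field $J\partial_{\vartheta_2}$ is, up to sign, $\dot{\mathbf x}=b\,\mathbf n/\sqrt3$, $\dot{\mathbf v}=\sqrt3\,a\,\mathbf n$. This gives
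\begin{equation}\label{eq:top}
\dot a=\frac{bc}{\sqrt3},\qquad\dot b=\sqrt3\,ac,\qquad\dot c=-\frac{4ab}{\sqrt3}.
\end{equation}
So the field is tangent to $\mathcal T$, and along it
\[
\dot\vartheta_0=\frac{2b}{\sqrt3},\qquad\frac{d\vartheta_1}{d\vartheta_0}=\frac b{2(1-a^2)}.
\]
In one period of $\vartheta_0$, the angle $\vartheta_1$ increases by $\pi\bigl(1-\frac3{16}\mu^2+O(\mu^4)\bigr)$. For every large integer $h$ we can thus choose $\mu$ so that the increase is $\pi(1-\frac1{2h})$. Call the resulting three-torus $\mathcal T_h$.

Let $\tilde\vartheta_0$ be the reparametrisation of $\vartheta_0$ that fixes $0$ and makes $d\vartheta_1/d\tilde\vartheta_0$ constant. By symmetry it fixes all multiples of $\pi/2$. The function
\[
\beta=4h\vartheta_1-(2h-1)\tilde\vartheta_0\in\R/2\pi\Z
\]
is constant along the flow. Since $4h$ and $2h-1$ are coprime, its level sets $T_\beta$ are connected. They are embedded holomorphic tori that foliate $\mathcal T_h$.

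The map $\iota_1$ reverses all three angles, $\iota_2$ adds $\pi$ to $\vartheta_2$, and $\kappa$ adds $\pi$ to $\vartheta_0$ and $\vartheta_2$. Hence
\begin{equation}\label{eq:sym}
\iota_1T_\beta=T_{-\beta},\qquad\iota_2T_\beta=T_\beta,\qquad\kappa T_\beta=T_{\beta+\pi},\qquad e^{it}T_\beta=T_{\beta+4ht}.
\end{equation}

\begin{lemma}\label{lem:meet}
The three-torus $\mathcal T_h$ is disjoint from $\Sigma_y^\pm$ whenever $y\in\C\times\{0\}$. It meets $C_\alpha$ transversally, at the eight points with $\vartheta_0=\pm\pi/2$ and $\vartheta_1\equiv\alpha$, $\vartheta_2\equiv\alpha+\pi/2$ modulo $\pi$.
\end{lemma}

\begin{proof}
On these spheres $|v_2|^2=3|x_2|^2$, which proves the first statement. On $C_\alpha$ write $x_2=e^{i\alpha}\sin t_1$ and $v_2=ie^{i\alpha}\sin t_2$. The equations of $\mathcal T_h$ become $\sin t_1\sin t_2=0$ and $\sin^2t_2-3\sin^2t_1=1-\mu^2$. Their solutions are $\sin t_1=0$, $\sin^2t_2=1-\mu^2$. These are non-degenerate, and they are the points listed.
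\end{proof}

\begin{lemma}\label{lem:nondeg}
A solution of $\Delta f=12f$ vanishes in each of the following cases.
\begin{enumerate}
\item It is defined on $\Sigma_o^+$ and invariant under $\iota_1$ and $\iota_2$.
\item It is defined on $C_{\pi/2}$ and $\tau^*f=-f$.
\item It is defined on $T_0\subset\mathcal T_h$ and invariant under $\iota_1$ and $\iota_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\Sigma_o^+$ the solutions are the linear functions of the component of $y_-$ in $o^\perp$. No non-zero one is fixed by both $\iota_1$ and $\iota_2$.

On $C_{\pi/2}$ the Fourier mode $(l_1,l_2)$ has eigenvalue $3l_1^2+9l_2^2$. If this is $12$, then $l_1+l_2$ is even. But $\tau$ acts on $C_{\pi/2}$ by $(x,v)\mapsto(-x,-v)$, so every solution satisfies $\tau^*f=f$.

On $T_0$, the time $t$ of \eqref{eq:top} and $\vartheta_2$ are conformal coordinates. The equation reads
\[
f_{tt}+f_{\vartheta_2\vartheta_2}+\bigl(4a^2+\tfrac43b^2\bigr)f=0.
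\]
Expand $f$ in the modes $e^{il\vartheta_2}$. Since $4a^2+\frac43b^2<4$, those with $|l|\ge2$ vanish. Those with $l=\pm1$ are excluded by $\iota_2$. So $f$ depends only on $t$.

By \eqref{eq:top}, $c$ solves the same equation, so the Wronskian $w=c\dot f-\dot cf$ is constant. Where $c\neq0$ we find
\[
\frac d{d\vartheta_0}\Bigl(\frac fc+\frac{\sqrt3\,w}{2\mu^2}\,\frac{\cot\vartheta_0}b\Bigr)
=\frac{\sqrt3\,w}{2\mu^2}\cot\vartheta_0\,\frac{d(b^{-1})}{d\vartheta_0}
=\frac{3\sqrt3\,w}{8}\,\frac{\cos^2\vartheta_0}{b^3}.
\]
The function in brackets is meromorphic with bounded derivative, so it has no poles. It is periodic, so $w=0$. Thus $f$ is a multiple of $c$. Since $\iota_1^*c=-c$, we get $f=0$.
\end{proof}

\section{The manifolds \texorpdfstring{$M_{m,n}$}{M(m,n)}}\label{sec:examples}

Let $n$ be prime to $6$, and let $\zeta=e^{2\pi i/n}$ act on $\C^2$ as a scalar. Put
\[
G_0=\langle\zeta\rangle,\qquad G=\langle\zeta,\tau\rangle,\qquad\hat G=G_0\rtimes\langle\iota_1,\iota_2,\kappa\rangle.
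\]
The group $G$ is dihedral of order $2n$, and $S_-$ is the union of the tori $C_\alpha$ with $\alpha\in\frac\pi n\Z$. Choose $m$ distinct large integers $h$ prime to $n$. Let $S_+$ be the union of
\begin{enumerate}
\item[(a)] the $2n$ spheres $\Sigma^\pm_y$ with $y\in G_0\,o$;
\item[(b)] the $n$ tori $C_\alpha$ with $\alpha\in\frac\pi2+\frac\pi n\Z$;
\item[(c)] for each chosen $h$, the $2n$ tori $T_\beta\subset\mathcal T_h$ with $\beta\in\frac\pi n\Z$.
\end{enumerate}
Each of these $m+2$ families is $\hat G$-invariant and is a single $G$-orbit. For (c) this follows from \eqref{eq:sym}.

\begin{prop}
These data form a configuration.
\end{prop}

\begin{proof}
We check disjointness. Two distinct spheres can meet only if their centres are at distance $\pi/3$, which is impossible for odd $n$. A sphere $\Sigma_y^\pm$ can meet $C_\alpha$ only if $y$ makes an angle $\pi/6$ with $e^{i\alpha}\R^2$. The angles that occur are multiples of $\pi/2n$, and $3\nmid n$.

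By Lemma \ref{lem:meet}, the tori $C_\alpha$ in $S$ meet $\mathcal T_h$ where
\begin{equation}\label{eq:levels}
\beta=4h\alpha\mp(2h-1)\tfrac\pi2.
\end{equation}
These are odd multiples of $\pi/2n$, so they avoid the tori (c). This proves (C1).

The classes of the spheres cancel in pairs. Each torus is swept out by a loop under a circle action on $B$, so it is null-homologous because $B$ is simply connected. This gives (C2). Finally, (C3) is Lemma \ref{lem:nondeg}.
\end{proof}

Consider the spheres
\[
\Pi_1=\{x=(0,1)\},\qquad\Pi_2=\{v=(0,i)\}.
\]
Each generates $H_2(B;\Z)$ and is disjoint from $S_+$ and from every $\mathcal T_h$. The involution $\tau$ acts on $\Pi_j$ as the reflection in the equator $\gamma_j=\Pi_j\cap S_-$. The two equators generate $H_1(C_0;\Z)$. The spheres bound the chain
\[
\mathcal W=\{x\cos t+v\sin t=(0,e^{it}):0\le t\le\pi/2\}.
\]

\begin{lemma}\label{lem:parity}
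The intersection number of $\mathcal W$ is odd with each of the families \textup{(a)} and \textup{(b)}, and even with each family \textup{(c)}.
\end{lemma}

\begin{proof}
On $\Sigma_y^\pm$, the point $x\cos t+v\sin t$ is at distance $|t\mp\pi/6|$ from $y$, while $(0,e^{it})$ is at distance $\pi/2$. So $\mathcal W$ misses $\Sigma_y^+$ and meets $\Sigma_y^-$ once, at $t=\pi/3$.

For $0<\alpha<\pi$, a point of $\mathcal W\cap C_\alpha$ has $x_1=v_1=0$ and $t=\alpha/2$, and there is exactly one such point. All these intersections are transverse, and $n$ is odd.

The tori (c) bound in pairs inside $\mathcal T_h$, which misses $\partial\mathcal W$.
\end{proof}

\begin{prop}\label{prop:adm}
All integers $N$ of one parity are admissible.
\end{prop}

\begin{proof}
Since $B\setminus S$ is simply connected, every $g\in\hat G$ has a lift to $P_N$ with $g^*\theta=\chi(g)\theta$, unique up to the circle action. The cyclic group $G_0$ lifts in $n$ ways. These are permuted by the $2$-group $\hat G/G_0$, so one of them is normalised by all lifts of elements of $\hat G$.

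Near $C_0$, the pair $(P_N,\theta-\gamma)$ differs from the model by a flat bundle. Suppose this bundle is trivial, and choose an isomorphism. The stabiliser $\langle\iota_1,\iota_2,\kappa\rangle$ of $C_0$ then has a unique lift agreeing with its action on the model. Together with the lift of $G_0$, this lifts $\hat G$. Transporting the isomorphism to the other components of $S_-$ by $G_0$ shows that $N$ is admissible.

It remains to compute the holonomy of the flat bundle along $\gamma_j$. The normal direction of $\gamma_j$ in $\Pi_j$ is parallel along $\gamma_j$, so the model has trivial holonomy along a push-off in this direction. The holonomy is therefore $\exp(\pm i\eps^{-1}\int(F_0+\eps F_1))$, with the integral taken over a hemisphere of $\Pi_j$.

The two hemispheres give the same integral, since $\tau$ reverses both the curvature and the orientation of $\Pi_j$. So the holonomy is $(-1)^{d_j}$, where $d_j$ is the degree of $P_N$ on $\Pi_j$, pushed off $C_0$ in a parallel direction.

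Modulo $2$, the difference $d_1-d_2$ is $\mathcal W\cdot S_+$, which is even by Lemma \ref{lem:parity}. Both degrees change parity when $N$ increases by one. Hence both are even for one parity of $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Theorem \ref{thm:glue}, it suffices to find infinitely many admissible $N$ for which $M=M_N$ has the stated topology.

Let $R\cong C_0\times\mathbb{RP}^2$ be the union of the cores of the Atiyah--Hitchin fibres, and put $M^\circ=M\setminus R$. Then $M^\circ\cong\bar P/G$, where $\bar P=P_N\cup X_+$ has a semi-free circle action with orbit space $B\setminus S_-$ and fixed set $S_+$.

\emph{Fundamental group.} The space $\bar P$ is simply connected, because its orbit space is and there are fixed points. So $\pi_1(M^\circ)=G$. A meridian of $R$ represents an odd element, and such an element normally generates $G$. Hence $M$ is simply connected. Its Euler characteristic is that of $S_+/G$, namely $2$, so $b_3=2b_2$.

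\emph{Homology away from $2$.} Use coefficients in $\Z[\frac12]$. The Thom isomorphism gives $H_2(M)=H_2(M^\circ)$. Put $B'=B/G_0\cong(\Sph^3/\Z_n)\times\Sph^2$ and $S'=S_+/G_0$. Indicate the eigenspaces of $\tau$ by $\pm$.

Since $\tau$ reverses the normal orientation of $S_-$, removing $S_-$ does not change $H_*(B')^+$. Nor does it change homology in degrees at most one. As $\tau$ reverses the circle, the Gysin sequence of $\bar P/G_0$ gives
\[
H_3(B')^+\xrightarrow{\ \partial\ }H_1(B',S')^-\longrightarrow H_2(M)\longrightarrow H_2(B')^+=0,
\]
where $\partial$ is the cap product with the Euler class. Here $H_3(B')^+=\Z[\frac12]\oplus\Z_n$, and the torsion is generated by a loop times $\Sph^2$. Every component of $S'$ lifts to $B$, so
\[
H_1(B',S')^-\cong H_1(B')\oplus H_0(S')^-=\Z_n\oplus\Z[\tfrac12]^{m+1}.
\]
The free generator of $H_3(B')$ has intersection number $\pm1$ with the spheres. So $\partial$ maps it to a generator of a free summand.

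On the torsion subgroups, $\partial$ is multiplication by $\pm N+N_0$ for a constant $N_0$. Indeed, the Euler classes for $N$ and $N'$ differ by a class on $B'$ that has degree $\pm(N-N')$ on $\Sph^2$. Choose $N$ with $\pm N+N_0\equiv0$ modulo $n$. This is compatible with Proposition \ref{prop:adm}, since $n$ is odd. We obtain $H_2(M;\Z[\frac12])\cong\Z[\frac12]^m\oplus\Z_n$.

\emph{No $2$-torsion.} Now use coefficients in $\Z_2$. It suffices to show that $\dim H^2(M)\le m$. Put $B^\circ=(B\setminus S_-)/G$ and $S^\circ=S_+/G$, and let $w$ generate $H^1(B^\circ)$. The class $w$ is non-zero on the image of $C_{\pi/2}$, so $\dim H^1(B^\circ,S^\circ)=m+1$.

The equivariant Thom class of $S_-$ restricts to $w^3\ne0$ at a point of $S_-$. So $H^2_G(B)\to H^2(B^\circ)$ is onto, and
\[
\dim H^2(B^\circ)\le\dim H^2(G)+\dim H^2(B)=2.
\]
The Gysin sequence now gives $\dim H^2(M^\circ)\le m+3$. Since $w$ is non-zero on a meridian of $R$, there is an exact sequence
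\[
0\longrightarrow H^2(M)\longrightarrow H^2(M^\circ)\longrightarrow H^1(R)\cong\Z_2^3.
\]
The last map evaluates a class on the normal circle bundles over $\gamma_1$, $\gamma_2$ and $\mathbb{RP}^1$. We show that it is onto.

The class $w^2$ maps to $(0,0,1)$, because $w^2w'\neq0$ for any two distinct non-zero classes $w,w'\in H^1(\Sph^3/Q_8)$.

Next consider two circle bundles: $M_0\to B$, and one defined like $P_N$, but with $k=1$ along the family (b) and no other singularity. The group $G$ lifts to both. This follows as in Proposition \ref{prop:adm}, because a fibre-reversing lift of $\tau$ is an involution when $\tau$ has a fixed point in the base. The quotients are $\mathrm O(2)$-bundles. Their classes $w_2$ pull back to $M^\circ$, extending across the fixed surfaces since these have codimension four.

On the circle bundle over $\gamma_j$, such a class equals $w_1(L)[\gamma_j]$, where $L\to C_0$ is the real line bundle fixed by $\tau$. This is the degree of the original bundle on $\Pi_j$ modulo $2$. The two degrees are $(1,1)$ for the first bundle. For the second they are distinct, by Lemma \ref{lem:parity}. So the map is onto, and $\dim H^2(M)\le m$.
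\end{proof}

We write $M_{m,n}$ for any of the manifolds $M_N$ just obtained, with $N$ large.

\section{Circle actions}\label{sec:circle}

\begin{prop}\label{prop:inv}
There is a class $u\in H^2(M_{1,n};\Z)$ with $u^3=\pm6$ and $p_1\cdot u=0$.
\end{prop}

\begin{proof}
Let $Y=\{0\le\beta\le\pi/n\}\subset\mathcal T_h$. This is the product of a two-torus and an interval, bounded by $T_0$ and $T_{\pi/n}$. Its stabiliser in $G$ is generated by an odd involution $\tau'$, which exchanges the two boundary tori and acts by $-1$ on $H_1(Y)$. The other translates of $Y$ are disjoint from it.

By \eqref{eq:levels}, exactly two of the flat tori in $S$ meet $Y$. They are of the form $C_\alpha\subset S_-$ and $C_{\alpha+\pi/2}\subset S_+$, and each meets $Y$ in four points. These eight intersections have the same sign. Indeed, they are permuted transitively by the group generated by $\diag(\pm1,\pm1)$ and the scalar $i$, which preserves $Y$ and all orientations.

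After an equivariant isotopy, we may assume that $Y$ coincides with a normal fibre of $S$ near each of these points and is radial near its boundary. The preimage of $Y$ in $\bar P$ then descends to a closed submanifold $Z^4\subset M_{1,n}$, once the Atiyah--Hitchin fibres are filled in. It is orientable, because $\tau'$ reverses both $Y$ and the circle. It contains four Atiyah--Hitchin fibres, two Taub--NUT fibres, and the torus $T$ that is the image of $T_0$. Thus $Z$ has Euler characteristic $6$ and $b_1(Z)=0$, so $b_2(Z)=4$.

Join two inequivalent points of $Y\cap C_{\alpha+\pi/2}$ to $T_0$ by arcs, and join $T_0$ to $T_{\pi/n}$ by a third arc. Choose the arcs so that they and their images under $\tau'$ are disjoint. Over them lie disjoint spheres $E_1,E_2,E_0$ in $Z$. We have $E_0^2=0$, and we orient $Z$ so that $E_1^2=E_2^2=1$.

Upstairs, the class of $E_0$ is $\tau'$-invariant, so $E_0\cdot T=\pm2$. The orthogonal complement of $E_1$ and $E_2$ thus has rank two and contains a non-zero isotropic vector. Hence $\sign Z=2$.

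The self-intersection of a boundary torus is the Euler number of the circle bundle over a parallel torus in $Y$. So $T_0^2+T_{\pi/n}^2$ is the sum of the numbers $k$ over the eight points. The sign is fixed by the model $\mathbb{CP}^2$, which lies over a ball with one point of weight $k=1$, and in which all lines have square $1$. Therefore $2\,T^2=4-16$, that is, $T^2=-6$.

The normal bundle of $\mathcal T_h$ in $B$ is trivial, because it is orientable and equivariant for a free two-torus action. The projection to $B$ maps the normal bundle $\nu$ of $Z$ to that of $Y$. This map is an isomorphism except along $T$, where it vanishes transversally, as one sees from the Hopf map $\C^2\to\R^3$. So the rational Euler class of $\nu$ is dual to $\pm T$.

Let $u$ be dual to $Z$. Then $u^3=e(\nu)^2=-6$, and the signature theorem gives $p_1\cdot u=3\sign Z+e(\nu)^2=0$.
\end{proof}

For manifolds with torsion-free homology, the next result is a case of \cite[Theorem 3.3]{DW}. We follow the same strategy, with the spin condition replacing the hypothesis on torsion.

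\begin{prop}\label{prop:noaction}
Let $M$ be a closed, simply connected spin six-manifold with $H^2(M;\Q)=\Q u$, $u^3\neq0$ and $b_3>0$. If $p_1(M)=0$ rationally, then every smooth circle action on $M$ is trivial.
\end{prop}

\begin{proof}
Suppose there is an effective action. Let $t$ generate $H^2(B\Sph^1)$, and lift $u$ to equivariant cohomology. We use two known facts.
\begin{itemize}
\item By \cite[Proposition 4.3]{DW}, the even rational cohomology of each fixed component is a truncated polynomial algebra generated by $u$. These algebras have total dimension $4$, and $u$ has distinct weights on distinct components.
\item Since $M$ is spin, the fixed set of each finite subgroup of the circle is orientable \cite[Lemma 10.1]{BT}.
\end{itemize}

If an oriented submanifold $Z^4$ is dual to $\lambda u$, then $u^2[Z]=\lambda u^3[M]$ and $3\sign Z=-\lambda^3u^3[M]$. Hence
\begin{equation}\label{eq:sign}
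\lambda\ne0\implies u^2[Z]\cdot\sign Z<0.
\end{equation}
This excludes a four-dimensional fixed component. The Euler characteristic is less than $4$, so the fixed set is either two surfaces $\Sigma,\Sigma'$, or a surface $\Sigma$ and two points $p,q$.

Normalise $u$ to have weight zero on $\Sigma$. Let $n_1,n_2\ge1$ be the coprime weights of the normal bundle of $\Sigma$. The equivariant Pontryagin class is then
\begin{equation}\label{eq:p1}
p_1=c\,ut+(n_1^2+n_2^2)t^2
\end{equation}
for some $c\in\Q$.

Suppose that $n_1>1$, and let $Z$ be the four-dimensional component of the fixed set of $\Z_{n_1}$ that contains $\Sigma$. Its signature is the sum of the signs of its isolated fixed points. If this is non-zero, those points all have the same sign. By localisation $u^2[Z]$ has that sign too, contradicting \eqref{eq:sign}. So $\sign Z=0$ and $\lambda=0$.

The equivariant class dual to $Z$ is therefore a multiple of $t$, namely $\pm n_2t$. It follows that $Z$ contains the whole fixed set. Its normal bundle has weight $n_2$ at each fixed component, and degree zero on each fixed surface. The same holds with the indices exchanged.

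\emph{Two surfaces.} Applying the last paragraph to both surfaces, we see that their weights agree. Then \eqref{eq:p1} gives $c=0$. Let $d_1,d_2$ be the degrees of the normal line bundles of $\Sigma'$. Restricting \eqref{eq:p1} to $\Sigma'$ gives $n_1d_1+n_2d_2=0$.

Either $n_1=n_2=1$, or one of the two degrees vanishes. In both cases $n_2d_1+n_1d_2=0$, so the equivariant Euler class of the normal bundle of $\Sigma'$ is $\pm n_1n_2t^2$. Let $a\ne0$ be the weight of $u$ on $\Sigma'$. Localising $\int_Mu^2=0$ gives $a\cdot u[\Sigma']=0$, a contradiction.

\emph{A surface and two points.} Let $l\ge2$, and suppose that the component through $p$ of the fixed set of $\Z_l$ has positive dimension. Being orientable, it contains another fixed point. If it contains $\Sigma$, it is one of the manifolds $Z$ above. So in every case it contains $q$.

By symmetry, for each $l$ the points $p$ and $q$ have equally many weights divisible by $l$. Their positive weights $w_1,w_2,w_3$ are therefore the same. By \eqref{eq:p1}, $c=0$ and
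\[
w_1^2+w_2^2+w_3^2=n_1^2+n_2^2.
\]
This is impossible if $n_1=n_2=1$. If $n_1>1$, say, then two of the $w_j$ are multiples of $n_1$ and the third is $n_2$, so it is impossible again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The manifold $M_{1,n}$ is spin, since it has an $\mathrm{SU}(3)$-structure. By Theorem \ref{thm:A} and Proposition \ref{prop:inv}, it satisfies the remaining hypotheses of Proposition \ref{prop:noaction}.
\end{proof}

\end{document}
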